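# Rationally connected varieties over the Fargues–Fontaine curve and over $\mathbb Q_p^{\mathrm{nr}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every rationally connected variety over the function field of the Fargues–Fontaine curve of a $p$-adic field has a rational point. In particular this field is $C_1$, as conjectured by Fargues. For constant varieties we bound the height of the point independently of the residue cardinality. Letting that cardinality tend to infinity, we deduce the $C_1$ conjecture of Lang, Manin and Kollár for $\mathbb Q_p^{\mathrm{nr}}$, and for every henselian discretely valued field of mixed characteristic with algebraically closed residue field.

## 1. Introduction

A *rationally connected variety* over a field of characteristic zero means a smooth projective geometrically integral variety that is rationally connected over the algebraic closure. Let $E/\mathbb Q_p$ be finite, with uniformizer $\pi$ and residue field $\mathbb F_q$. Let $C\supset\mathbb F_q$ be a complete algebraically closed nonarchimedean field. Let $X=X_{E,C}$ be the schematic Fargues–Fontaine curve, with function field $K$.

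In [Fa1], Fargues obtains local class field theory from the geometry of the linear systems $(B^{\varphi=\pi^d}\setminus\{0\})/E^\times$ on this curve. For an ordinary curve, the other geometric foundation of class field theory is Tsen's theorem, which concerns nonlinear equations on the same linear systems. Fargues conjectured its analogue for $X$ in [Fa2, Conjecture 3.10]. We prove this conjecture, together with the stronger analogue of the Graber–Harris–Starr theorem.

**Theorem A.** *Every rationally connected variety over $K$ has a $K$-point. Consequently:*

1. *$K$ is $C_1$: every form of degree $d\geq1$ in more than $d$ variables over $K$ has a nontrivial zero.*
2. *$H^i_{\text{ét}}(X,\mathcal F)=0$ for every torsion sheaf $\mathcal F$ and every $i\ge3$.*

The curve then yields a theorem about classical fields.

**Theorem B.** *Let $F$ be a henselian discretely valued field of characteristic $0$ with algebraically closed residue field of characteristic $p$. Every rationally connected variety over $F$ has an $F$-point.*

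In particular, every rationally connected variety over a $p$-adic field acquires a point over a finite unramified extension. There is no restriction on $p$, on the dimension, or on the reduction.

### Previous results

Fargues proved that $\operatorname{Br}(K)=0$ [Fa2]. Bartling proved that $\operatorname{cd}_\ell K\le1$ for $\ell\ne p$ [Ba]. He deduced the prime-to-$p$ part of Theorem A(2), which is [Fa2, Conjecture 3.9]. The archimedean analogue of Theorem A, for real curves without real points, is the subject of a recent preprint of Wu [Wu], which uses complex analysis.

The $C_1$ conjecture predicts that separably rationally connected varieties over $C_1$ fields have rational points; see [Es2]. It is known for finite fields [Es1], for function fields of curves over algebraically closed fields [GHS, dJS], and for the equal characteristic analogues of the fields in Theorem B [CT2]. The fields of Theorem B are the remaining case in Lang's classical list of $C_1$ fields. For these fields the main previous results were as follows.

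- Lang treated hypersurfaces [La]. Manin and Colliot-Thélène treated surfaces [CT1].
- Duesler and Knecht proved the result over $\mathbb Q_p^{\mathrm{nr}}$ for $p$ outside a finite set depending on the Hilbert polynomial [DK].
- Esnault, Levine and Wittenberg proved that a rationally connected variety $V$ has a zero-cycle of degree one when $p>\dim V+1$ [ELW].
- Pieropan reduced the conjecture in characteristic zero to terminal Fano varieties [Pi].

To my knowledge, Theorems A and B, including both consequences in Theorem A, are new.

### Method

The proof of Graber, Harris and Starr uses the fact that a proper morphism to an irreducible variety is surjective if its image contains a nonempty open set. Spaces of sections over $X$ are not varieties. We prove a substitute for this fact, Theorem 5.3, from the following result.

**Theorem C.** *If $C'/C$ is an extension of complete algebraically closed fields, then*
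$$H^0(X_{E,C'},\Omega^1_{X_{E,C'}/X_{E,C}})=0.$$

Here $\Omega^1$ is the sheaf of ordinary Kähler differentials. The theorem says that a section defined over $C'$ is very free in a resolution of its Zariski closure over $X$.

Several ideas come from earlier work. The proof of Theorem C uses the Grauert–Mülich argument, Miyaoka's construction of foliations from slopes, and the algebraization method of Bost [Bo] and Bogomolov–McQuillan [BM]. Lemma 3.2 is a Banach space relative of the Jacobian criterion of Fargues–Scholze [FS]. Degenerating a multisection is the strategy of [GHS, dJS]. The final specialization follows [CT2].

### General results used

- **Néron–Popescu** [Po]. A regular homomorphism of noetherian rings is a filtered colimit of smooth ones.
- **Resolution** (Hironaka; see [Te]). An integral excellent noetherian $\mathbb Q$-scheme has a resolution by a blow-up. Dedekind schemes of characteristic zero are excellent.
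- **Greenberg** [Gr]. A finite polynomial system over a henselian discrete valuation ring of characteristic zero has a solution if it has one modulo every power of the maximal ideal.
- **Rational curves** [Ko, IV.3.9, IV.3.11]. Over an algebraically closed field of characteristic zero, any finite subset of a rationally connected variety $V$ lies on a curve $\rho:\mathbb P^1\to V$ with $\rho^*T_V$ ample. Rational connectedness is open in smooth projective families in characteristic zero.
- **Hogadi–Xu** [HX, Corollary 1.5]. A field of characteristic zero is $C_1$ if all rationally connected varieties over it have rational points.
- **Berkovich spaces** [Be]. The $C$-points are dense in Berkovich affine space over $C$. In the open unit disc, the remaining points, called nonclassical, form a connected dense subset.

## 2. The curve

A *geometric field* is an algebraically closed field $C\supset\mathbb F_q$, complete for a nontrivial real valuation $v$. Put $|x|=2^{-v(x)}$ and $\mathfrak m_C=\{|x|<1\}$. Extensions of geometric fields are isometric. For a perfect $\mathbb F_q$-algebra $R$, put $\mathbf W(R)=W(R)\otimes_{W(\mathbb F_q)}\mathcal O_E$.

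Consider series $\sum_{i\gg-\infty}[x_i]\pi^i\in\mathbf W(C)[1/\pi]$ with $|x_i|$ bounded. The ring $B(C)$ is their completion for the valuations
$$v_r\Big(\sum[x_i]\pi^i\Big)=\inf_i\,(v(x_i)+ri),\qquad r>0.$$
Finite sums are dense in $B(C)$. Put
$$P_d(C)=B(C)^{\varphi=\pi^d},\qquad P(C)=\bigoplus_{d\ge0}P_d(C),\qquad X=\operatorname{Proj}P(C).$$
We use the following results of [FF, Chapters 1, 4, 6, 8]; see also [FS, §II.2].

**(F1)** For $0\ne f\in B(C)$, the function $r\mapsto v_r(f)$ is finite, concave and piecewise affine with integer slopes. It has finitely many breaks on each compact interval, and $v_{qr}(\varphi f)=qv_r(f)$. The multiplicative norm $\|f\|=2^{-v_1(f)}$ makes each $P_d(C)$ an $E$-Banach space.

**(F2)** We have $P_0(C)=E$, and
$$\ell:\mathfrak m_C\to P_1(C),\qquad \ell(z)=\sum_{n\in\mathbb Z}[z^{q^{-n}}]\pi^n$$
is a continuous bijection. For $d\ge1$, every nonzero element of $P_d(C)$ is a product of $d$ elements of $P_1(C)$, uniquely up to order and $E^\times$. This is the factorization theorem underlying the description of $\mathrm{Div}^d$ in [Fa1].

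**(F3)** The scheme $X$ is an integral Dedekind scheme. Its closed points are the divisors of the nonzero elements of $P_1(C)$. They have degree one and algebraically closed residue fields. Degree identifies $\operatorname{Pic}X$ with $\mathbb Z$, and $H^0(X,\mathcal O(d))=P_d(C)$.

**(F4)** Every vector bundle is a sum of stable bundles $\mathcal O(\lambda)$, $\lambda\in\mathbb Q$. Slopes add under tensor product. We have $H^0(\mathcal O(\lambda))=0$ exactly when $\lambda<0$, and $H^1(\mathcal O(\lambda))=0$ when $\lambda\ge0$.

A bundle is called *positive*, *negative*, and so on, if all its slopes are. A bundle receiving a generically surjective map from a positive (respectively nonnegative) bundle is positive (respectively nonnegative).

For extensions $C',C_i,C^*$ of $C$, we write $X',X_i,X^*$ for the curves and $K',K_i,K^*$ for their function fields. Pullback along $X'\to X$ takes $\mathcal O(\lambda)$ to $\mathcal O(\lambda)$. The preimage of a closed point is one reduced closed point. All other points of $X'$ lie over the generic point of $X$.

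A point $w\in\mathbb P^n(K)$ extends to $X\to\mathbb P^n$. Its *height* is $\deg w^*\mathcal O(1)$. The height is at most $e$ exactly when $w$ has homogeneous coordinates in $P_e(C)$.

## 3. Ultraproducts and a Hensel lemma

Let $\mathfrak u$ be an ultrafilter on a set $I$. "For most $i$" means for all $i$ in some member of $\mathfrak u$. For normed groups $A_i$, let $\prod_{\mathfrak u}A_i$ be the group of bounded families modulo those with $\lim_{\mathfrak u}\|a_i\|=0$. The class of $(a_i)$ is written $\lim a_i$ and has norm $\lim_{\mathfrak u}\|a_i\|$.

Let $C_i$ be geometric fields containing $C$. Then $C^*=\prod_{\mathfrak u}C_i$ is a complete field. It is algebraically closed, because monic polynomials of fixed degree with bounded coefficients have bounded roots.

**Proposition 3.1.** *There are isometric isomorphisms $\prod_{\mathfrak u}P_d(C_i)\cong P_d(C^*)$, compatible with products and with $P(C)$, such that $\lim\ell(z_i)=\ell(\lim z_i)$ whenever $\sup|z_i|<1$.*

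*Proof.* Call $z=(z_i)$ admissible if $\sup|z_i|<1$. Since $\|\ell(z_i)\|=\sup_n|z_i|^{q^{-n}}2^{-n}$, this is equivalent to boundedness of $(\ell(z_i))$. Let $S$ be the polynomial $E$-algebra with one variable for each admissible family. Evaluation gives maps
$$S_d\to\prod\nolimits_{\mathfrak u}P_d(C_i),\qquad S_d\to P_d(C^*).$$
The second map is onto by (F2). The first is onto for $d=0$ because $E$ is locally compact. For $d>0$, factor each member of a bounded family, and scale all factors but one to have norm in $(1/2,1]$. The last factor is then bounded, so the first map is again onto.

It remains to show, for a homogeneous polynomial $G$ in finitely many admissible families, that
$$\|G(\ell(\lim z_i))\|=\lim\nolimits_{\mathfrak u}\|G(\ell(z_i))\|.$$
The series $\ell$ converges uniformly on admissible families, so we may replace it by a finite truncation. After multiplication by a power of $\pi$, the expression is then the value of a fixed element $\sum_{n\ge0}[g_n(T)]\pi^n$ of $\mathbf W(\mathbb F_q[T_1^{1/p^\infty},\dots,T_N^{1/p^\infty}])$. Its norm at $z$ is $\sup_n|g_n(z)|2^{-n}$. As $|g_n(z)|\le1$, this is a uniform limit of finite maxima, and so commutes with $\lim_{\mathfrak u}$. ∎

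A *split bundle* is a direct sum of line bundles, possibly zero. We norm its sections by identifying each summand with some $\mathcal O(d)$. We write $\operatorname{Tot}$ for total space and $\mathbb P$ for the bundle of lines.

**Lemma 3.2.** *Let $\mathcal A,\mathcal M$ be split bundles on $X$, and let $Z\subset\operatorname{Tot}(\mathcal A\oplus\mathcal M)$ be a closed subscheme. Let $w=(a,b):X^*\to Z$ be an $X$-morphism along which $Z/X$ is smooth. Suppose $\mathcal T=w^*T_{Z/X}$ satisfies*
$$H^1(\mathcal T)=0,\qquad H^0(\mathcal T)\to H^0(X^*,\mathcal M)\text{ is onto}.\tag{H}$$
*If $b=\lim b_i$, then $a=\lim a_i$ for some $a_i$ with $(a_i,b_i)\in Z(X_i)$ for most $i$.*

*Proof.* The pullback of $\mathcal O(1)$ to the total space is ample. Thus the ideal of $Z$ has a presentation
$$\mathcal O(-d')^{k'}\to\mathcal O(-d)^k\to\mathcal I\to0.$$
This gives a vector of equations $F$ and a matrix of relations $S$, with $SF=0$. Their entries are polynomials with coefficients in $P(C)$. By Proposition 3.1, evaluation of these polynomials commutes with $\lim$.

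The pullback $\mathcal N$ of the normal bundle of $Z$ is the kernel of $S(w)$. The Jacobian of $F$ gives an exact sequence $0\to\mathcal T\to\mathcal A\oplus\mathcal M\to\mathcal N\to0$ on $X^*$. By (H), the partial Jacobian
$$J:H^0(X^*,\mathcal A)\to H^0(\mathcal N)=\ker\big(S(w)\mid P_d(C^*)^k\big)$$
is onto. By the open mapping theorem there is $c>0$ such that each nonzero $y$ in the target equals $Jh$ for some $h$ with $\|h\|<c\|y\|$.

Choose any $a_i^0$ with limit $a$, and put $\epsilon_i=\|F(a_i^0,b_i)\|$. Then $\lim_{\mathfrak u}\epsilon_i=0$. We claim that the following holds for most $i$.

$(*)$ If $\|a'-a_i^0\|\le c\epsilon_i$ and $y=F(a',b_i)$ satisfies $0<\|y\|\le\epsilon_i$, then there is $h$ with $\|h\|\le c\|y\|$ and $\|F(a'-h,b_i)\|\le\|y\|/2$.

Otherwise, choose counterexamples $a_i',y_i$ for most $i$. Choose $t_i\in E^\times$ with $\|y_i/t_i\|\in(1/2,1]$. Then $\lim t_i=0$ and $\lim a_i'=a$. The nonzero vector $y=\lim y_i/t_i$ is killed by $S(w)$. Write $y=Jh$ with $h=\lim h_i$ and $\|h\|<c\|y\|$. Taylor's formula gives
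$$\lim t_i^{-1}F(a_i'-t_ih_i,b_i)=y-Jh=0.$$
So $t_ih_i$ satisfies the conclusion of $(*)$ for most $i$, a contradiction.

Iterate $(*)$, starting at $a_i^0$. By the ultrametric inequality and completeness, this gives a zero $a_i$ of $F(\cdot,b_i)$ with $\|a_i-a_i^0\|\le c\epsilon_i$. ∎

**Corollary 3.3.** *Let $\mathcal B_1,\dots,\mathcal B_m,\mathcal M$ be split bundles, with $\mathcal B_1\subset\mathcal O^{n+1}$ of full rank. Let*
$$\mathcal Y\subset\mathbb P(\mathcal B_1)\times_X\cdots\times_X\mathbb P(\mathcal B_m)\times_X\operatorname{Tot}\mathcal M$$
*be closed. Let $w\in\mathcal Y(X^*)$ lie over $b=\lim b_i$. Suppose $\mathcal Y/X$ is smooth along $w$, and $w^*T_{\mathcal Y/X}$ satisfies* (H). *Then, for most $i$, there is a point of $\mathcal Y(K_i)$ over $b_i$ whose image in $\mathbb P^n(K_i)$ has height at most $\deg w^*\mathcal O_{\mathbb P(\mathcal B_1)}(1)$.*

*Proof.* Put $d_j=\deg w^*\mathcal O_{\mathbb P(\mathcal B_j)}(1)$ and $\mathcal A=\bigoplus\mathcal B_j(d_j)$. Homogeneous coordinates lift $w$ to the $\mathbb G_m^m$-torsor over $\mathcal Y$ inside $\operatorname{Tot}(\mathcal A\oplus\mathcal M)$. Let $Z$ be the closure of this torsor. Its tangent bundle along the lift is an extension of $w^*T_{\mathcal Y/X}$ by $\mathcal O^m$, so it satisfies (H). Apply Lemma 3.2. For most $i$ all $m$ components of $a_i$ are nonzero, and they give the required point. ∎

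## 4. Proof of Theorem C

### 4.1. Lattices of differentials

In this section $x$ denotes a closed point of $X'$, and $\mathcal O_x$ its local ring. For an intermediate field $K\subset L\subset K'$, put
$$\Omega_L=K'\otimes_L\Omega_{L/K}\subset\Omega_{K'/K},\qquad
\mathcal E_{L,x}=\sum_{f\in L\cap\mathcal O_x}\mathcal O_x\,df\subset\Omega_L.$$
Each $\mathcal E_{L,x}$ spans $\Omega_L$, and each element of $\Omega_L$ lies in $\mathcal E_{L,x}$ for all but finitely many $x$. These modules are therefore the stalks of a torsion-free quasi-coherent sheaf $\mathcal E_L$ on $X'$, with generic fibre $\Omega_L$.

**Lemma 4.1.** *Suppose that $\operatorname{ord}_x$ is trivial on $L$, or that $L$ contains a uniformizer at $x$. Then $\mathcal E_{L,x}=\mathcal E_{K',x}\cap\Omega_L$. Moreover $\mathcal E_{K'}=\Omega^1_{X'/X}$.*

*Proof.* Put $R=L\cap\mathcal O_x$ and $A=K\cap\mathcal O_x$. The map $R\to\mathcal O_x$ is regular, since all residue fields have characteristic zero. By Néron–Popescu, $\Omega_{\mathcal O_x/R}$ is flat, so it embeds in $\Omega_{K'/L}$. The first assertion now follows from the exact sequence
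$$\mathcal O_x\otimes_R\Omega_{R/A}\to\Omega_{\mathcal O_x/A}\to\Omega_{\mathcal O_x/R}\to0.$$
The hypothesis holds at every $x$ when $L=K$. Hence $\Omega^1_{X'/X}$ is torsion-free, which gives the second assertion. ∎

For $L/K$ finitely generated, let $U_L\subset\Omega_L$ be the $K'$-span of $H^0(\mathcal E_L)$. Let $\mathcal Q_L$ be the image of $\mathcal E_L$ in the constant sheaf $\Omega_L/U_L$.

**Lemma 4.2.** *$\mathcal Q_L$ is a negative vector bundle, possibly zero.*

*Proof.* Choose finitely many global sections spanning $U_L$. The sheaf $\mathcal E_L\cap U_L$ is the union of its coherent subsheaves containing these sections. These subsheaves are nonnegative bundles, so $H^1(\mathcal E_L\cap U_L)=0$. Thus the zero map $H^0(\mathcal E_L)\to H^0(\mathcal Q_L)$ is onto. Every coherent subsheaf of $\mathcal Q_L$ is therefore negative. Those of full rank have degrees bounded above, so their ascending chains stop. Hence $\mathcal Q_L$ is coherent. ∎

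### 4.2. Rigid points are defined over $C$

**Proposition 4.3.** *If $L/K$ is finitely generated and $\mathcal Q_L=0$, then $L=K$.*

*Proof.* Choose global sections $\omega_1,\dots,\omega_k$ of $\mathcal E_L$ spanning $\Omega_L$. There is a finite generating set $\Lambda$ of $L/K$ such that, at every $x$, each $\omega_j$ is an $\mathcal O_x$-combination of the $df$ with $f\in\Lambda\cap\mathcal O_x$. Indeed, any generating set works at almost all $x$, and we enlarge it for the others.

Let $w\in\mathbb P^n(K')$ be the Segre image of $(f)_{f\in\Lambda}\in(\mathbb P^1)^\Lambda$. Let $d$ be its height and $a\in P_d(C')^{n+1}$ its coordinates. If $d=0$ we are done, so suppose $d\geq1$. The image $\mathcal G$ of $w^*\Omega_{\mathbb P^n}\to\mathcal E_L$ contains the $\omega_j$, so it is nonnegative.

Let $F$ be a vector of homogeneous generators of the ideal of the Zariski closure of $w$ over $K$. Clear denominators, so that each generator has coefficients in some $P_e(C)$. The kernel $\mathcal T\subset\mathcal O(d)^{n+1}$ of the Jacobian $J$ of $F$ at $a$ fits into an exact sequence
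$$0\to\mathcal O\to\mathcal T\to\mathcal G^\vee\to0.$$
To see this, note that $\mathcal T$ and the preimage of $\mathcal G^\vee$ under the Euler sequence are saturated subsheaves with the same generic fibre. Thus $\mathcal T$ is nonpositive. So $H^0(\mathcal T)$ is finite-dimensional over $E$ and does not change when $C'$ is extended.

Choose a geometric field $C''\supset C'$ of cardinality greater than $2^{\aleph_0}$, and put $A=P_d(C'')^{n+1}$.

*There are at most $2^{\aleph_0}$ zeros of $F$ near $a$ in $A$.* By Hahn–Banach over $E$, there is a continuous linear map $\phi:A\to E^b$ that is injective on $\ker J$. We claim that $\|h\|\le c\|Jh\|$ on $\ker\phi$ for some $c$. If not, there is a sequence $h_i\in\ker\phi$ with $\|h_i\|\in(1/2,1]$ and $Jh_i\to0$. Its limit $h$ over a nonprincipal ultrapower of $C''$ lies in $\ker J$, and hence already lies in $A$. Then $\lim_{\mathfrak u}\|h_i-h\|=0$. So $\phi(h)=0$ and $h=0$, a contradiction.

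For $a',a''$ within $\epsilon$ of $a$, we have
$$F(a')-F(a'')=J(a'-a'')+O(\epsilon\|a'-a''\|).$$
For small $\epsilon$, the map $\phi$ is therefore injective on the zeros of $F$ in this ball. This proves the assertion.

*If $L\ne K$, there are more zeros than this.* Factor the nonzero coordinates of $a$, and list all the factors as $\ell(c_1),\dots,\ell(c_N)$. Let $C_j\subset C'$ be the completed algebraic closure of $C(c_1,\dots,c_j)$. If $L\ne K$, then $C_N\ne C$. Let $j$ be the last index with $C_j\ne C_{j-1}$, and let $H$ be the completion of $C_{j-1}(c_j)$.

For $u\in C''$ with $|u|<\operatorname{dist}(c_j,C_{j-1})$, the substitution $c_j\mapsto c_j+u$ defines an isometric $C_{j-1}$-embedding $\sigma_u:H\to C''$. As $u\to0$, these embeddings tend pointwise to the inclusion.

Given $\epsilon>0$, every $\sigma_u$ with $u$ small enough extends to $C_N=\widehat{\overline H}$ so that $|\sigma_uc_i-c_i|<\epsilon$ for all $i$. Indeed, approximate the $c_i$ by elements algebraic over $H$. Suitable $p$-th power iterates of these lie in a simple separable extension $H(\theta)$. By continuity of roots, we may choose $\sigma_u\theta$ close to $\theta$. Any further extension to $\overline H$ is isometric and has the required property.

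We thus obtain zeros $\sigma_ua$ of $F$ in any prescribed neighbourhood of $a$, for more than $2^{\aleph_0}$ values of $u$. The element $\ell(c_j+u)$ divides a nonzero coordinate of $\sigma_ua$. By (F2), a given zero arises from at most $2^{\aleph_0}$ values of $u$. This contradicts the first assertion. ∎

### 4.3. A global form produces a rigid point

Suppose that $H^0(\mathcal E_{K'})\ne0$. Then $U_L\ne0$ for some finitely generated $L$. We will contradict Proposition 4.3.

**Step 1: adjoining the field of definition of $U_L$.** Let $L^+\subset K'$ be the field of definition over $L$ of the subspace $U_L\subset K'\otimes_L\Omega_{L/K}$. We claim that
$$\deg\mathcal Q_{L^+}\ge\deg\mathcal Q_L,\quad\text{with equality only if }\mathcal Q_L\xrightarrow{\sim}\mathcal Q_{L^+}.\tag{1}$$

Choose a coherent subsheaf $\mathcal V\subset\mathcal E_L$ of full rank that contains global sections spanning $U_L$, and whose stalks have bases in $\Omega_{L/K}$. At almost all $x$, use the differentials of a transcendence basis. At each remaining $x$, use the span of sufficiently many $df$ with $f\in L\cap\mathcal O_x$. Then $\mathcal U=\mathcal V\cap U_L$ is nonnegative, and $\mathcal V/\mathcal U\subset\mathcal Q_L$ is negative.

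The connection $d_{K'/L}\otimes1$ on $\Omega_L$ has a $K'$-linear second fundamental form
$$\beta:U_L\otimes(\Omega_L/U_L)^\vee\to\Omega_{K'/L}=\Omega_{K'}/\Omega_L.$$
At $x$, order a basis $e_1,\dots,e_n\in\Omega_{L/K}$ of $\mathcal V_x$ so that $\mathcal U_x$ has a basis
$$e_i+\sum_{j>k}a_{ij}e_j\quad(1\le i\le k),\qquad a_{ij}\in\mathcal O_x.$$
Then $L^+=L(a_{ij})$, and the values of $\beta$ on the corresponding basis are the $da_{ij}$. These lie in $\mathcal E_{L^+,x}$ and span $\Omega_{L^+}/\Omega_L$.

Let $\mathcal C$ be the cokernel of $\mathcal Q_L\to\mathcal Q_{L^+}$. We have shown that $\beta$ induces a generically surjective map
$$\mathcal U\otimes(\mathcal V/\mathcal U)^\vee\to\mathcal C/\text{torsion}.$$
The source is positive. So $\deg\mathcal C\ge0$, with equality only if $\mathcal C=0$. The kernel of $\mathcal Q_L\to\mathcal Q_{L^+}$ has degree at most $0$, with equality only if it vanishes. This proves (1).

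Among finitely generated $L$ with $U_L\ne0$, choose $L_0$ maximizing the nonpositive integer $\deg\mathcal Q_L$. Put
$$L_{n+1}=L_n^+,\qquad M=\bigcup_nL_n,\qquad U=\bigcup_nU_{L_n}\subset\Omega_M.$$
By (1), all the $\mathcal Q_{L_n}$ are identified with one negative bundle $\mathcal Q$. It is the image of $\mathcal E_M$ in $\Omega_M/U$. Its rank $r$ is positive by Proposition 4.3. By construction, $U$ is spanned by elements of $\Omega_{M/K}$.

**Step 2: a foliation.** Each $K$-derivation $D:M\to M$ defines a $K'$-linear form $\langle D,\cdot\rangle$ on $\Omega_M$. Let $\mathfrak F$ be the $M$-space of derivations killing $U$. Since $U$ is defined over $M$, the space $K'\otimes_M\mathfrak F$ is dual to the generic fibre of $\mathcal Q$.

Put $R_x=M\cap\mathcal O_x$. Choose $y_1,\dots,y_r\in R_x$ whose differentials form a basis of $\mathcal Q_x$. Let $\partial_1,\dots,\partial_r\in\mathfrak F$ be the dual basis. Since $df\equiv\sum\partial_i(f)\,dy_i$ modulo $U$, we have
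$$\partial_i(R_x)\subset R_x.\tag{2}$$

For $\omega\in H^0(\mathcal E_{L_n})$, the expression $\langle[D,D'],\omega\rangle$ is an alternating $M$-bilinear form on $\mathfrak F$. By (2) it is integral at every $x$. It is therefore a global section of the negative bundle $\bigwedge^2\mathcal Q$, and so vanishes. Thus $\mathfrak F$ is closed under brackets.

Let $M_0\subset M$ be the field of elements killed by $\mathfrak F$.

**Step 3: $\operatorname{trdeg}(M/M_0)\le r$.** Suppose $f_1,\dots,f_{r+1}\in M$ are algebraically independent over $M_0$, and put $f_0=1$. Let $H$ be the supremum of their pole divisors on $X'$, and put $c=\deg H$. Let $g_1,\dots,g_N$ be the monomials of degree $n$ in $f_0,\dots,f_{r+1}$, so that $N=\binom{n+r+1}{r+1}$.

Let $\mathrm{Fil}^j\subset K'^N$ consist of the vectors $a$ such that
$$\sum_k a_k\,D_1\cdots D_i(g_k)=0\quad\text{for all }0\le i<j\text{ and all }D_1,\dots,D_i\in\mathfrak F.$$
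The intersection of these spaces is zero. Indeed, it is defined over $M$, and its $M$-points are stable under the coordinatewise action of $\mathfrak F$. Take a nonzero $M$-point of minimal support, with one coordinate equal to $1$. Its derivatives have smaller support, so they vanish. It would thus be a linear relation among the $g_k$ over $M_0$, which is impossible.

For $a\in\mathrm{Fil}^j$, the expression $\sum a_kD_1\cdots D_j(g_k)$ is $M$-multilinear in the $D_i$. It is symmetric by Step 2. Suppose also that $a\in\mathcal O_x^N$. Let $h$ be one of the $f_i$ of least order at $x$, so that $g_k/h^n\in R_x$. Leibniz's rule, the vanishing of lower order terms, and (2) give
$$\sum_k a_k\,\partial_{i_1}\cdots\partial_{i_j}(g_k)
=h^n\sum_k a_k\,\partial_{i_1}\cdots\partial_{i_j}(g_k/h^n)\in h^n\mathcal O_x.$$
So $\mathrm{Fil}^\bullet$ induces a filtration of $\mathcal O_{X'}^N$ whose $j$-th graded piece embeds in $(\operatorname{Sym}^j\mathcal Q)(nH)$.

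Let $\rho_j$ be the rank of this piece, and let $-\mu<0$ be the largest slope of $\mathcal Q$. Then
$$0=\deg\mathcal O_{X'}^N\le\sum_j\rho_j(cn-j\mu).$$
Hence at least half of the total rank occurs in degrees $j\le J=\lfloor2cn/\mu\rfloor$. This gives
$$\frac12\binom{n+r+1}{r+1}\le\sum_{j\le J}\rho_j\le\binom{J+r}{r}=O(n^r),$$
which is false for large $n$.

**Step 4: finite generation.** We have $\Omega_{M_0}\subset U$, and $U$ has codimension $r$ in $\Omega_M$. So Step 3 gives $U=\Omega_{M_0}$.

Choose $y_1,\dots,y_r\in L_0$ whose differentials form a basis of $\Omega_M/U$, with dual derivations $\partial_i$. The $y_i$ are a transcendence basis of $M/M_0$. Choose $M_1\subset M_0$, finitely generated over $K$, such that $M_2=M_1L_0$ is algebraic over $M_1(y_1,\dots,y_r)$. Then $M_2$ is stable under the $\partial_i$.

The space $U_{L_n}=U\cap\Omega_{L_n}$ is spanned by the forms $df-\sum\partial_i(f)\,dy_i$ with $f\in L_n$. So $L_n\subset M_2$ implies $L_{n+1}\subset M_2$. Thus $M=M_2$. Its subfield $M_0$ is therefore finitely generated over $K$, and $M_0\ne K$ because $U\ne0$.

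**Step 5: removing ramification.** Choose global sections $\omega_1,\dots,\omega_k$ of $\mathcal E_{K'}$ spanning $U=\Omega_{M_0}$. Let $S$ be the finite set of $x$ at which some $\omega_j$ is not in $\mathcal E_{M_0,x}$. By Lemma 4.1, each $x\in S$ lies over the generic point of $X$, and $\operatorname{ord}_x$ is nontrivial on $M_0$.

Fix $0\ne t\in P_1(C)$. For $x\in S$ choose $t_x\in P_1(C')$ with divisor $x$, and put $\tau_x=t_x/t$. This is a uniformizer at $x$. Let
$$L=M_0(\tau_x:x\in S).$$
By Lemma 4.1, the $\omega_j$ are global sections of $\mathcal E_L$. So $\Omega_{M_0}\subset U_L$.

The form $d\log\tau_x$ belongs to $\mathcal E_L$ away from $x$. This holds also at the zero of $t$, because multiplying $\tau_x$ by an element of $K^\times$ does not change the form. At $x$, choose $g\in M_0$ with $m=\operatorname{ord}_x(g)\ne0$. Then
$$d\log\tau_x-\tfrac1m\,d\log g=\tfrac1m\,d\log(\tau_x^m/g)\in\mathcal E_{L,x},$$
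and $d\log g\in U_L$. Thus $d\log\tau_x$ defines a global section of $\mathcal Q_L$, which vanishes by Lemma 4.2.

Hence $U_L=\Omega_L$, although $L\ne K$. This contradicts Proposition 4.3 and proves Theorem C. ∎

## 5. A Nullstellensatz and an identity principle

**Lemma 5.1.** *Let $\mathcal M$ be a split bundle on $X$, and $w:X'\to\mathbb P^n\times\operatorname{Tot}\mathcal M$ an $X$-morphism. Let $\mathcal Y\subset\mathbb P^n\times\mathbb P^{n'}\times\operatorname{Tot}\mathcal M$ be a projective resolution of the closure of its image. Then $w$ lifts to $\mathcal Y$, the morphism $\mathcal Y\to X$ is smooth along the lift, and $w^*T_{\mathcal Y/X}$ is positive.*

*Proof.* The generic point of $X'$ maps to the generic point of $\mathcal Y$, and the valuative criterion gives the lift. The scheme $\mathcal Y$ is flat over $X$, with smooth generic fibre. Suppose $x'\in X'$ lies over a closed point $x\in X$. A uniformizer at $x$ remains one at $x'$, so it is not in $\mathfrak m_{w(x')}^2$. The fibre over $x$ is therefore regular, hence smooth, at $w(x')$.

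The map $w^*\Omega_{\mathcal Y/X}\to\Omega^1_{X'/X}$ is generically injective, hence injective. By Theorem C its source has no global sections, so it is negative. ∎

The Nullstellensatz fails for general perfectoid algebras [Gl]. It holds for equations on the curve.

**Theorem 5.2.** *Let $Y\subset\mathbb P^n_K$ be closed. If $Y(K')$ has a point of height at most $e$, then so does $Y(K)$.*

*Proof.* By (F2) we may assume that $C'$ is the completed algebraic closure of $C(c_1,\dots,c_N)$. The Berkovich point defined by $(c_1,\dots,c_N)$ is the limit of a bounded family of $C$-points along some ultrafilter. So $C'$ embeds over $C$ in an ultrapower $C^*$ of $C$. Apply Lemma 5.1 to the resulting $X^*$-point. Then apply Corollary 3.3 with $\mathcal M=0$ and all $C_i=C$. ∎

For a divisor $D$ on $X$, we view $H^0(X,\mathcal O(D))$ as a subset of $K\subset\mathbb P^1(K)$.

**Theorem 5.3 (identity principle).** *Let $Y\subset\mathbb P^n_K\times\mathbb P^1_K$ be closed, and let $D$ be a divisor of degree one. Suppose the fibre $Y_\lambda$ has a $K$-point of height at most $e$ for all $\lambda$ in a nonempty open subset of $H^0(X,\mathcal O(D))$. Then the same holds for every $\lambda\in H^0(X,\mathcal O(D))$, and for $\lambda=\infty$.*

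*Proof.* For an extension $C'$, call $\lambda\in\mathbb P^1(K')$ *good* if $Y_\lambda(K')$ has a point of height at most $e$. By Theorem 5.2, this does not depend on the geometric field over which $\lambda$ is considered.

*Limits of good points are good.* Suppose $\mu_i\in P_c(C_i)^2$ is a bounded family of coordinates of good points, and $\mu=\lim\mu_i\ne0$. Choose coordinates in $P_e(C_i)^{n+1}$ for points of the fibres, scaled to have norm in $(1/2,1]$. Their limit is nonzero and satisfies the equations of the fibre over $[\mu]$, by Proposition 3.1. So $[\mu]$ is good.

Write $H^0(X,\mathcal O(D))=(\beta_1/\beta_0)P_1(C)$, with $\beta_0,\beta_1\in P(C)$ homogeneous and $\deg\beta_0=\deg\beta_1+1$. For $z\in\mathfrak m_{C'}$ put $\lambda(z)=\beta_1\ell(z)/\beta_0$. Let $\mathbb D$ be the Berkovich open unit disc over $C$. Goodness of $\lambda(z)$ can be tested over the completed algebraic closure of $C(z)$. So it depends only on the point of $\mathbb D$ defined by $z$. Let $G\subset\mathbb D$ be the set of points for which $\lambda(z)$ is good.

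Suppose $\xi_i\to\xi$ in $\mathbb D$ along an ultrafilter, and represent $\xi_i$ by $z_i\in C_i$. After discarding a set of indices outside the ultrafilter, $\sup|z_i|<1$, and $z=\lim z_i\in C^*$ represents $\xi$. Since limits of good points are good, $G$ is closed. By hypothesis $G$ contains all $C$-points of a small open disc. It therefore contains a nonclassical point.

*The set $G$ is a neighbourhood of each of its nonclassical points.* Otherwise we can take $\xi\in G$ nonclassical and $\xi_i\notin G$ as above. Choose a point of $Y_{\lambda(z)}(K^*)$ of height at most $e$. Apply Lemma 5.1 with $\mathcal M=\mathcal O(D)$, obtaining $\mathcal Y$ and a positive bundle $\mathcal T=w^*T_{\mathcal Y/X}$ on $X^*$.

Since $z\notin C$, the function $\lambda(z)$ vanishes at a point of $X^*$ lying over the generic point of $X$. It is thus transcendental over $K$. Hence the differential
$$\mathcal T\to\mathcal M\cong\mathcal O(1)$$
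is nonzero. Its image has positive degree, so it is onto. Its kernel is nonnegative: a nonzero negative quotient of the kernel would give, by pushout, a quotient bundle of $\mathcal T$ of degree at most $-1+1=0$. So (H) holds. Corollary 3.3 gives $\xi_i\in G$ for most $i$, a contradiction.

The nonclassical points are connected and dense, so $G=\mathbb D$. This proves the first assertion.

Finally, fix $0\ne t\in P_1(C)$. The pairs $(\pi^i\beta_0,\beta_1t)$ represent good points and tend to $(0,\beta_1t)$. So $\infty$ is good. ∎

## 6. A pencil of multisections

Let $k$ be any field of characteristic zero. For $a\ge1$, let $\mathbb T=\operatorname{Tot}\mathcal O_{\mathbb P^1_k}(a)$. Let $\overline{\mathbb T}=\mathbb T\cup\mathbb T_\infty$ be the $\mathbb P^1$-bundle obtained by adding the section at infinity.

**Proposition 6.1.** *Let $V$ be a rationally connected variety over $k$ with $V(k)=\varnothing$. There exist $a\ge1$, a closed subscheme $Y\subset\mathbb P^n\times\overline{\mathbb T}$, and a lift $\gamma:\mathbb P^1_k\to Y$ of the zero section, such that:*

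1. *$Y\to\overline{\mathbb T}$ is smooth along $\gamma$, and $\gamma^*T_{Y/\overline{\mathbb T}}$ is ample.*
2. *For every field $k'/k$, if $Y^\infty=Y\cap(\mathbb P^n\times\mathbb T_\infty)$ has a $k'$-point, then so does $V$.*

*Proof.* **A curve through a Galois orbit.** Choose a closed point $P\in V$. Identify its residue field with $k[s]/(\delta)$ for a monic irreducible $\delta$. Let $\mathfrak p\in\mathbb P^1_k$ be the point $\delta=0$. The roots $\alpha_i$ of $\delta$ correspond to the geometric points $P_i$ above $P$.

Over a finite extension $L/k$ containing the $\alpha_i$, there is a curve $\rho_0:\mathbb P^1_L\to V_L$ with $\rho_0^*T_V$ ample and $\rho_0(s_i)=P_i$ for some $s_i\in L$. Put $m=[L:k]$, so $m\ge2$. Write $L=k(\theta)$, and let $\Phi$ be the monic minimal polynomial of $\theta$.

Choose $g\in L[s]$ of degree greater than $m\deg\delta$, with $g\equiv s_i$ modulo $(s-\alpha_i)^m$ for all $i$. Put $\rho=\rho_0\circ g$. Then $\rho^*T_V(-m\mathfrak p)$ is ample.

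**The pencil.** Put $\mathcal L=\mathcal O(\mathfrak p)$ and $\mathbb T=\operatorname{Tot}\mathcal L^{m-1}$, so that $a=(m-1)\deg\delta$. Let $Z\subset\operatorname{Tot}\mathcal L\times_{\mathbb P^1}\mathbb T$ be defined by
$$\Phi(y)+\lambda y=0,\qquad y\in\mathcal L,\quad\lambda\in\mathcal L^{m-1}.$$
Here the coefficient of $y^{m-j}$ in $\Phi$ is viewed as a section of $\mathcal L^j\supset\mathcal O$. The map $Z\to\mathbb T$ is finite flat of degree $m$. Its restriction to the zero section is $Z_0=\operatorname{Spec}\mathcal R$, where
$$\mathcal O+\mathcal O(-m\mathfrak p)\otimes_kL\ \subset\ \mathcal R=\bigoplus_{j=0}^{m-1}\mathcal O(-j\mathfrak p)\theta^j\ \subset\ \mathcal O\otimes_kL.$$

The map $\rho$ factors through a morphism $\bar\rho:Z_0\to V$. This needs checking only at $\mathfrak p$. By our choice of $g$, the map
$$\mathcal O_{V,P}\to L[s]/(\delta^m)=\prod_iL[s]/(s-\alpha_i)^m$$
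is evaluation at $P$, followed by the coefficient field inclusion $k[s]/(\delta)\to k[s]/(\delta^m)$. So $\rho^*\mathcal O_{V,P}$ lies in $\mathcal O_{\mathfrak p}+\delta^m(\mathcal O_{\mathfrak p}\otimes L)\subset\mathcal R_{\mathfrak p}$.

Over $\mathbb P^1\setminus\mathfrak p$ the bundle $\mathcal L$ is trivial. There the cover $Z$ extends across $\lambda=\infty$ by the degree $m$ map
$$\mathbb P^1_y\to\mathbb P^1_\lambda,\qquad y\mapsto-\Phi(y)/y.$$
We obtain a finite flat cover $Z^+$ of $\mathbb T^+=\mathbb T\cup\overline{\mathbb T}|_{\mathbb P^1\setminus\mathfrak p}$. Since $\Phi(0)\ne0$, it is étale along $y=0$, which lies over $\lambda=\infty$.

**The scheme $Y$.** Let $Y^\circ=\operatorname{Hom}_{\mathbb T^+}(Z^+,V\times\mathbb T^+)$. It is smooth over $\mathbb T^+$, because $Z^+$ is finite flat and $V$ is smooth. Taking graphs makes it an open subscheme of the relative Hilbert scheme
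$$\mathcal H=\operatorname{Hilb}^m(V\times Z^+/\mathbb T^+).$$
Choose a closed embedding $\mathcal H\subset\mathbb P^n\times\mathbb T^+$. Let $Y$ be the closure of $Y^\circ$ in $\mathbb P^n\times\overline{\mathbb T}$.

The morphism $\bar\rho$ defines $\gamma:\mathbb P^1\to Y^\circ$. The relative tangent bundle along $\gamma$ is the pushforward of $\bar\rho^*T_V$ to $\mathbb P^1_k$. It contains the pushforward of $\rho^*T_V(-m\mathfrak p)$ as a subsheaf of full rank, so it is ample. This proves (1).

For (2), take a $k'$-point of $Y^\infty$. If it lies over $\mathfrak p$, the residue field of $P$ embeds in $k'$, and we are done. Otherwise it is a point of $\mathcal H$. Over the henselization of $\mathbb T^+$ at its image, $Z^+$ splits off a section through $y=0$. The length of the part of the universal subscheme above this section is locally constant. It equals one on $Y^\circ$, hence also on the closure of $Y^\circ$. Our point thus gives a subscheme of $V_{k'}$ of length one. ∎

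## 7. Points over the curve

**Lemma 7.1.** *Let $Y\subset\mathbb P^n_K\times\mathbb P^1_K$ be closed. Let $\mathcal B\subset\mathcal O_X^{n+1}$ be split of full rank, and let $\mathcal M=\mathcal O(D)$ with $\deg D\ge1$. Let $\mathcal Y$ be the schematic closure of $Y\cap(\mathbb P^n\times\mathbb A^1)$ in $\mathbb P(\mathcal B)\times_X\operatorname{Tot}\mathcal M$.*

*Suppose $w\in\mathcal Y(X)$ lies over the zero section, $\mathcal Y\to\operatorname{Tot}\mathcal M$ is smooth along $w$, and its relative tangent bundle along $w$ is nonnegative. Then $Y_\infty$ has a $K$-point of height at most $e=\deg w^*\mathcal O_{\mathbb P(\mathcal B)}(1)$.*

*Proof.* The tangent sequence shows that (H) holds, over $C$ and over every extension. Apply Corollary 3.3, with all $C_i=C$, to sequences $b_i\to0$. It follows that $Y_\lambda$ has a $K$-point of height at most $e$ for all sufficiently small $\lambda\in H^0(X,\mathcal M)$. Now apply Theorem 5.3 to any divisor $D'\le D$ of degree one. ∎

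For varieties defined over $E$, this gives a uniform bound.

**Proposition 7.2.** *Let $V$ be a rationally connected variety over $E$ with $V(E)=\varnothing$. Take $Y,\gamma$ as in Proposition 6.1, and put $e=\deg\gamma^*\mathcal O_{\mathbb P^n}(1)$. Give $Y^\infty\subset\mathbb P^n\times\mathbb P^1$ its Segre embedding. For every finite extension $E'/E$, the scheme $Y^\infty$ has a point of height at most $e+1$ over the function field of $X_{E',C}$.*

*Proof.* Two nonproportional sections of $\mathcal O(1)$ define a map $f:X_{E',C}\to\mathbb P^1_E$ of height one. Pull back $Y$ and $\gamma$ along $f$. The pullback of $Y$ is smooth over $\operatorname{Tot}\mathcal O(a)$ along $w=\gamma\circ f$. In particular, near $w$ it is the closure of its generic fibre. Its relative tangent bundle along $w$ is positive, and $w$ has height $e$ in $\mathbb P^n$. Apply Lemma 7.1 with $\mathcal B=\mathcal O^{n+1}$. The coordinate $f$ adds one to the Segre height. ∎

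### Proof of Theorem A

Suppose $V(K)=\varnothing$, and apply Proposition 6.1 with $k=K$. We again restrict to a point $s=f$ of $\mathbb P^1(K)$. We must now control finitely many places of bad reduction.

Identify $\mathcal O(a)$ with $\mathcal O(a\cdot\infty)$, and let $\lambda$ be the resulting fibre coordinate on $\mathbb T$ over $\mathbb A^1_s$. After a linear change of coordinates in $\mathbb P^n_K$, the point $\gamma(0)$ is the origin of the standard affine chart, with coordinates $u_1,\dots,u_n$. By smoothness, after a further linear change there are polynomials $G_1,\dots,G_c,g\in K[u,s,\lambda]$ such that
$$g(0)=1,\qquad G_j\in u_j+(u_1,\dots,u_n)^2+(s,\lambda),$$
and $Y$ is defined by the $G_j$ on $\{g\ne0\}$.

Choose an isomorphism
$$\bigoplus_j\mathcal O(b_j\cdot\infty)\cong\gamma^*T_{Y/\overline{\mathbb T}},\qquad b_j\ge1.\tag{3}$$
In the coordinates $u$, the sections $1$ of the summands give vectors $\xi_j(s)\in K(s)^n$, regular at $s=0$. Choose a reduced divisor $\Sigma$ on $X$ outside which $Y$, $\gamma$, smoothness along $\gamma$, and (3) all spread out.

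Choose an integer $N_1$ large, and then $N_2$ large in terms of $N_1$. For each $x\in\Sigma$ with uniformizer $\tau$, and every $f\in K$ with $\operatorname{ord}_xf\ge N_2$, we then have
$$\begin{aligned}
\tau^{-N_1}G_j(\tau^{N_1}u',f,\tau^{N_2}\lambda')&\in u_j'+\tau\mathcal O_x[u',\lambda'],\\
g(\tau^{N_1}u',f,\tau^{N_2}\lambda')&\in1+\tau\mathcal O_x[u',\lambda'],\\
u(\gamma(f))&\in\tau^{N_1}\mathcal O_x^n,\\
\xi_j(f)&\in\tau^{-N_1}\mathcal O_x^n.
\end{aligned}\tag{4}$$
Take $f\in K^\times$ vanishing to order at least $N_2$ on $\Sigma$, with pole divisor $H$ of large degree. Put
$$\mathcal B=\mathcal O\oplus\mathcal O(-N_1\Sigma)^n,\qquad D=aH-N_2\Sigma.$$
We check the hypotheses of Lemma 7.1 for the fibre of $Y$ over $s=f$, and the section $w$ extending $\gamma(f)$. Let $\mathcal T$ denote the relative tangent sheaf along $w$.

Away from $\Sigma$, the model $\mathcal Y$ agrees near $w$ with the pullback of the spread-out scheme. So it is smooth over $\operatorname{Tot}\mathcal O(D)$ there, and $\mathcal T=\bigoplus\mathcal O(b_jH)$.

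At $x\in\Sigma$, the functions $u',\lambda'$ are coordinates on a chart containing $w$. The rescaled $G_j$ in (4) define a scheme that is smooth over the $\lambda'$-line along its special fibre. The function $g$ is invertible there. Near $w$ this scheme is flat over $\mathcal O_x$ and has the same generic fibre as $\mathcal Y$, so it equals $\mathcal Y$. Moreover $\mathcal T_x$ is saturated in $\tau^{N_1}\mathcal O_x^n$. By (4) it contains $\tau^{2N_1}\xi_j(f)$.

Thus $\mathcal T$ contains $\bigoplus\mathcal O(b_jH-2N_1\Sigma)$ as a subsheaf of full rank. For $\deg H$ large, $\mathcal T$ is positive and $\deg D\ge1$. Lemma 7.1 gives $Y^\infty(K)\ne\varnothing$. So $V(K)\ne\varnothing$, a contradiction.

Assertion (1) follows by Hogadi–Xu. Every algebraic extension of the $C_1$ field $K$ has cohomological dimension at most one.

For (2), let $j:\operatorname{Spec}K\to X$ be the generic point. The cone of $\mathcal F\to Rj_*j^*\mathcal F$ lies in degrees at most one and has zero generic stalk. Its cohomology sheaves are sums of skyscrapers at points with algebraically closed residue fields. So its hypercohomology vanishes in degrees at least two. The long exact sequence gives (2). ∎

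## 8. Unramified points

Let $E_h/E$ be unramified of degree $h$, and fix $C\supset\overline{\mathbb F}_q$. The ring $B(C)$ is the same for $E_h$ as for $E$, with Frobenius $\varphi^h$. Thus
$$H^0(X_{E_h,C},\mathcal O(e))=B(C)^{\varphi^h=\pi^e}.$$
As $h$ grows, a fundamental domain for Frobenius becomes a longer annulus, while a section of degree $e$ still has only $e$ zeros in it. We use this to extract a Witt vector solution.

**Proposition 8.1.** *Let $Z\subset\mathbb P^n_E$ be closed. Suppose there is $e$ such that, for every $h$, the scheme $Z$ has a point of height at most $e$ over the function field of $X_{E_h,C}$. Then $Z(E^{\mathrm{nr}})\ne\varnothing$.*

*Proof.* Fix finitely many homogeneous equations $G\in\mathcal O_E[T_0,\dots,T_n]$ for $Z$. For given $h$, put $Q=q^h$, and let $(a_0,\dots,a_n)$ be a nonzero solution in $B(C)^{\varphi^h=\pi^e}$. By (F1), the function $\psi(s)=\min_jv_s(a_j)$ is concave with integer slopes, and
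$$\psi(Qs)+eQs=Q\psi(s).$$
Its right derivative drops by exactly $e$ between $1$ and $Q$. So $\psi$ is affine on some interval
$$[r,Rr]\subset[1,Q],\qquad R=Q^{1/(e+1)}.$$
Approximation by finite sums shows that $\psi(s)=v(x)+is$ on this interval, for some $x\in C^\times$ and $i\in\mathbb Z$. Divide all the $a_j$ by $[x]\pi^i$. They remain a solution, and now $\psi=0$ on $[r,Rr]$.

Choose finite sums $b_j=\sum_i[x_{ji}]\pi^i$ with $v_s(a_j-b_j)\ge Rr$ on this interval. Then
$$\min_{j,i}\,(v(x_{ji})+is)=0\qquad\text{for all }s\in[r,Rr].$$
At an interior point the minimum can be attained only with $i=0$. Evaluating also at the endpoints, we obtain
$$\min_jv(x_{j0})=0,\qquad v(x_{ji})\ge-ir\quad(i\ge0),\tag{5}$$
and $v(x_{ji})+ir\ge(R-1)r$ for $i<0$.

Put $b_j^+=\sum_{i\ge0}[x_{ji}]\pi^i\in\mathbf W(C)$. Then $v_r(a_j)\ge0$ and $v_r(a_j-b_j^+)\ge(R-1)r$. Hence $v_r(G(b^+))\ge(R-1)r$ for each equation $G$. Writing $G(b^+)=\sum_{i\ge0}[y_i]\pi^i$, this says
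$$v(y_i)\ge(R-1-i)r.\tag{6}$$

Now let $h$ vary, and write $r_h,R_h$ for $r,R$. Let $A$ be the perfect ring of sequences $(x_h)$ in $C$ with $v(x_h)/r_h$ bounded below. Fix a nonprincipal ultrafilter. Let $\kappa$ be the quotient of $A$ by the sequences with $v(x_h)/r_h\to\infty$ along it. This is a perfect field.

By (5), the $b_j^+$ define elements of $\mathbf W(A)$, and at least one of their images in $\mathbf W(\kappa)$ is a unit. Since $R_h\to\infty$, (6) shows that these images satisfy all the equations $G$. After scaling, we have a solution in $\mathbf W(\kappa)$ with $T_j=1$ for some $j$.

Modulo $\pi^N$, the existence of such a solution is a finite polynomial system over $\mathbb F_q$, in $p$-power roots of the Teichmüller coordinates. It has a solution in $\kappa$, hence one in $\overline{\mathbb F}_q$. So the equations $G=0$, $T_j=1$ are solvable in $\mathcal O_{E^{\mathrm{nr}}}/\pi^N$ for every $N$. Greenberg's theorem completes the proof. ∎

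### Proof of Theorem B

First let $V$ be rationally connected over a $p$-adic field $E$. We claim that
$$V(E^{\mathrm{nr}})\ne\varnothing.\tag{7}$$
We may assume $V(E)=\varnothing$. Propositions 7.2 and 8.1 give $Y^\infty(E^{\mathrm{nr}})\ne\varnothing$. Proposition 6.1(2) then gives (7).

Now let $V$ be rationally connected over $F$ as in the theorem, and let $k$ be the residue field. By Greenberg's theorem we may assume that $F$ is complete. It is then finite over $W(k)[1/p]$. The Weil restriction of $V$ is geometrically a product of conjugates of $V$, so it is rationally connected. We may thus assume $F=W(k)[1/p]$.

By Néron–Popescu, $W(k)$ is a filtered colimit of smooth $\mathbb Z_p$-algebras. For one such algebra $A$, the variety $V$ comes from a closed subscheme $\mathcal V\subset\mathbb P^n_A$. Passing further along the system, we may assume that $\mathcal V$ is smooth over $A[1/p]$, with rationally connected fibres.

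Suppose $V(F)=\varnothing$. By Greenberg's theorem, $\mathcal V(W_N(k))=\varnothing$ for some $N$. The map $A\to W_N(k)$ factors through $W_N(k_0)$ for a finitely generated $\mathbb F_p$-subalgebra $k_0\subset k$.

The solutions of the equations of $\mathcal V$ in Witt vectors of length $N$, with a chosen coordinate equal to $1$, are the points of a $k_0$-scheme of finite type. Take the disjoint union over all choices of coordinate. This scheme has no $k$-point, so its generic fibre is empty. Its fibre over some closed point $k_0\to\mathbb F$ is therefore empty, where $\mathbb F$ is a finite field.

Since $A$ is smooth over $\mathbb Z_p$, the resulting map $A\to W_N(\mathbb F)$ lifts to $A\to W(\mathbb F)$. The pullback of $\mathcal V$ has rationally connected generic fibre over the $p$-adic field $E=W(\mathbb F)[1/p]$. It is projective and has no $W_N(\overline{\mathbb F})$-point. So its generic fibre has no $E^{\mathrm{nr}}$-point, contradicting (7). ∎

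## References

- [Ba] S. Bartling, *Sur la cohomologie étale de la courbe de Fargues–Fontaine*, arXiv:2206.14253.
- [Be] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.
- [BM] F. Bogomolov, M. McQuillan, *Rational curves on foliated varieties*, in *Foliation theory in algebraic geometry*, Springer, 2016.
- [Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).
- [CT1] J.-L. Colliot-Thélène, *Arithmétique des variétés rationnelles et problèmes birationnels*, Proc. ICM 1986.
- [CT2] J.-L. Colliot-Thélène, *Variétés presque rationnelles, leurs points rationnels et leurs dégénérescences*, Lecture Notes in Math. 2009 (2011).
- [dJS] A. J. de Jong, J. Starr, *Every rationally connected variety over the function field of a curve has a rational point*, Amer. J. Math. 125 (2003).
- [DK] B. Duesler, A. Knecht, *Rationally connected varieties over the maximally unramified extension of $p$-adic fields*, Rocky Mountain J. Math. 47 (2017).
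- [Es1] H. Esnault, *Varieties over a finite field with trivial Chow group of 0-cycles have a rational point*, Invent. Math. 151 (2003).
- [Es2] H. Esnault, *Rational points over $C_1$ fields*, arXiv:2308.08063.
- [ELW] H. Esnault, M. Levine, O. Wittenberg, *Index of varieties over Henselian fields and Euler characteristics of coherent sheaves*, J. Algebraic Geom. 24 (2015).
- [Fa1] L. Fargues, *Simple connexité des fibres d'une application d'Abel–Jacobi et corps de classe local*, Ann. Sci. ENS 53 (2020).
- [Fa2] L. Fargues, *$G$-torseurs en théorie de Hodge $p$-adique*, Compos. Math. 156 (2020).
- [FF] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).
- [FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
- [Gl] I. Gleason, *Perfectoid Nullstellensatz: results and counterexamples*, arXiv:2212.01901.
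- [GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).
- [Gr] M. Greenberg, *Rational points in Henselian discrete valuation rings*, Publ. Math. IHÉS 31 (1966).
- [HX] A. Hogadi, C. Xu, *Degenerations of rationally connected varieties*, Trans. Amer. Math. Soc. 361 (2009).
- [Ko] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.
- [La] S. Lang, *On quasi algebraic closure*, Ann. of Math. 55 (1952).
- [Pi] M. Pieropan, *On rationally connected varieties over $C_1$ fields of characteristic 0*, Algebra Number Theory 16 (2022).
- [Po] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986).
- [Te] M. Temkin, *Desingularization of quasi-excellent schemes in characteristic zero*, Adv. Math. 219 (2008).
- [Wu] P. Wu, *Approximation of sections over real curves*, arXiv:2611.41331.
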